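# Affine Dual Recourse and the Weak Distance to a Polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** The weak distance between two $n$-dimensional normed spaces measures how cheaply the identity of each can be written as a sum of operators that pass through the other. It has long been conjectured to be $O(\sqrt n)$. The question can be restated as one about affine dual recourse adaptation, an approximation technique from robust optimization. We disprove the conjecture. We also find the correct order when one unit ball is a polytope with polynomially many vertices or facets. Up to logarithmic factors, the largest weak distance is then $n^{\kappa}$, with the irrational exponent
$$\kappa=\frac12+\frac1{6+\sqrt2}=0.6348\ldots$$
For arbitrary pairs of spaces, we prove only the lower bound.

**Key words:** weak Banach–Mazur distance, affine recourse adaptation, nuclear norm, random polytopes

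## 1. Introduction

> "The hidden harmony is better than the obvious." – Heraclitus

John's theorem places every $n$-dimensional normed space within Banach–Mazur distance $\sqrt n$ of Euclidean space. Gluskin (1981) shows that two random polytopes can nevertheless be at distance of order $n$ from each other. Tomczak-Jaegermann (1984) introduces the *weak distance*, which replaces a single isomorphism by an average of factorizations. Gluskin's pairs are much closer in this sense, and the largest weak distance has been conjectured to be of order $\sqrt n$ (see Aubrun et al. 2020). Rudelson (1995) proves the upper bound $n^{13/14}$, up to logarithmic factors. The survey of Lassak and Szarek (2026) lists the maximal weak distance as one of the two basic questions about this notion.

Aubrun et al. (2020) study the closely related ratio of the projective to the injective tensor norm. They show that it is at least $n^{1/6}$, up to logarithmic factors, for any two $n$-dimensional spaces.

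The question has a counterpart in robust optimization. Building on Bertsimas and de Ruiter (2016), Ramachandra et al. (2021) dualize a two-stage conic problem twice and then require the new recourse to be affine. When the data are two norms and an operator, the resulting bound is the nuclear norm. A large weak distance therefore means that affine recourse is unexpectedly accurate for a whole family of problems. One step of our proof can be read as comparing an optimal nonlinear recourse with an affine one.

Several ideas are borrowed. Random polytopes are due to Gluskin (1981), and Gaussian factorizations to Benyamini and Gordon (1981). Adding coordinates to restrict the operators on a space is in the spirit of Pisier (1983). Our sampling estimate uses the compression argument of Littlestone and Warmuth (1986). The contributions are as follows.

1. We construct two $n$-dimensional spaces at weak distance at least $n^{\kappa}$, up to logarithmic factors. One unit ball has at most $n^3$ vertices. This disproves the $\sqrt n$ conjecture.
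2. We prove a matching upper bound whenever one unit ball has polynomially many vertices or facets, with no assumption on the other.
3. For the same class, we obtain the lower bound $n^{1-\kappa}=n^{0.365\ldots}$ on the projective/injective ratio, again up to logarithmic factors.

Whether two arbitrary spaces can be still farther apart remains open.

**Notation.** Spaces are real and finite dimensional, and $B_E$ is the unit ball of $E$. A *contraction* is an operator of norm at most one. We write $|\cdot|$ for the Euclidean norm and for cardinality, $|\cdot|_p$ for the $\ell_p$-norm, and $\|\cdot\|_{HS}$ for the Hilbert–Schmidt norm. Also $[n]=\{1,\dots,n\}$, and $a\otimes x$ is the operator $z\mapsto\langle a,z\rangle x$. The letter $\xi$ denotes a standard Gaussian vector. For $w:\ell_2^d\to E$, we put $\ell(w)=(\mathbb E\|w\xi\|^2)^{1/2}$. Throughout, $n$ is large. We write $a\lesssim b$ for $a\le C(\log n)^Cb$, where $C$ may depend only on the constant $c$ below, and $a\approx b$ when both inequalities hold.

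## 2. Weak distance and affine recourse

### 2.1. The weak distance

For normed spaces $E$ and $F$, let
$$\mathrm{wf}(E,F)=\inf\Big\{\sum_i\|u_i\|\|v_i\|\ \Big|\ u_i:E\to F,\ v_i:F\to E,\ \sum_iv_iu_i=I_E\Big\}.$$
The weak distance is $\mathrm{wd}(E,F)=\max\{\mathrm{wf}(E,F),\mathrm{wf}(F,E)\}$. By the separation theorem,
$$\mathrm{wf}(E,F)=\sup_{0\ne T:E\to E}\frac{\operatorname{tr}T}{\rho_T(E,F)},\qquad \rho_T(E,F)=\max_{\|u\|,\|v\|\le1}\operatorname{tr}(Tvu).\tag{1}$$
The number $\rho_I(E,F)$ is the projective/injective ratio of $E^*$ and $F$.

**Theorem 1.** *Fix $c\ge3$.*

*(i) For every large $n$, there are $n$-dimensional spaces $X,Y$ such that $B_X$ has at most $n^3$ vertices and $\mathrm{wd}(X,Y)\gtrsim n^\kappa$.*

*(ii) If $X,Y$ are $n$-dimensional and $B_X$ has at most $n^c$ vertices or at most $n^c$ facets, then $\mathrm{wd}(X,Y)\lesssim n^\kappa$. In particular, $\rho_I(X,Y)\gtrsim n^{1-\kappa}$.*

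We use the following published results.

- **John's theorem** (see Tomczak-Jaegermann 1989). Suppose $\dim E=d$ and the Euclidean ball is the ellipsoid of least volume containing $B_E$. Then $|z|\le\|z\|\le\sqrt d\,|z|$. Moreover, there is a finitely supported random $f$ with $|f|=\|f\|_E=\|f\|_{E^*}=1$ and $\mathbb E\,f\otimes f=I/d$. We call $f$ a *contact point*.
- **Pisier's estimate** (Pisier 1989, Chapters 2 and 3). For each $b:E\to\ell_2^k$, there is $b':\ell_2^k\to E$ with $\ell(b')\le1$ and $\operatorname{tr}(bb')\ge\ell(b^*)/(C\log(1+\dim E))$.
- **Symmetrization and contraction** (Ledoux and Talagrand 1991). For independent random functionals $\zeta_i$ on $E$,
$$\mathbb E\max_{z\in B_E}\Big|\sum_i\big(|\zeta_i(z)|-\mathbb E|\zeta_i(z)|\big)\Big|\le C\,\mathbb E\Big\|\sum_i\xi_i\zeta_i\Big\|.\tag{2}$$
From the same source, the $L_p$-norm of a seminorm of a Gaussian vector is at most $C\sqrt p$ times its mean.
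- **Chernoff's bound.** A sum of independent variables in $[0,a]$ with mean $\mu$ exceeds $6(\mu+ax)$ with probability at most $2^{-x}$.

### 2.2. Affine dual recourse adaptation

Consider the uncertainty set $B_X=\{z:|\langle h_i,z\rangle|\le1\ \forall i\}$ and the evaluation function $\|uz\|_Y$. Dualizing first the norm and then the uncertainty gives
$$\|u\|=\max_{\eta\in B_{Y^*}}\ \min_{\beta^\pm\ge0}\Big\{\sum_i(\beta_i^++\beta_i^-)\ \Big|\ \sum_i(\beta_i^+-\beta_i^-)h_i=u^*\eta\Big\}.$$
Now require $\beta^\pm$ to be affine in $\eta$, and let $y_i$ be the slope of $\beta_i^+-\beta_i^-$. Feasibility forces $u=\sum_ih_i\otimes y_i$ and $\beta^+_i(0)+\beta^-_i(0)\ge\|y_i\|$. The rule $\beta_i^\pm=(\|y_i\|\pm\langle\eta,y_i\rangle)/2$ attains equality. The affine bound is therefore the nuclear norm
$$\nu(u)=\min\Big\{\sum_i\|y_i\|\ \Big|\ u=\sum_ih_i\otimes y_i\Big\}=\max_{\|v\|\le1}\operatorname{tr}(uv).$$

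Consequently, $\rho_T(Y,X)=\max_{\|u\|\le1}\nu(Tu)$. To prove Theorem 1(i), we need an operator $T$ of large trace for which every $Tu$ has a cheap affine recourse. The basic tool is the following estimate, which can be read in terms of affine recourse over the vertices of a polytope.

**Proposition 1.** *Let $B_E=\operatorname{conv}\{\pm w_j:j\in[N]\}$. Every $w:\ell_2^d\to E$ can be written as $w=\sum_ja_j\otimes w_j$ with $\sum_j|a_j|\le C\sqrt{\log 2N}\,\ell(w)$.*

The propositions are proved in Appendix A.

### 2.3. A self-reproducing profile

Both halves of Theorem 1 use the same parameters:
$$R=n^{1/(6+\sqrt2)},\qquad \tau=\frac{\sqrt n}R=n^{1-\kappa},\qquad k_0=\frac{R^4}{\sqrt n},\qquad k_1=R^2k_0 .$$
Note that $R^7\le n\le R^8$. For $1\le k\le\sqrt n$, put $t=\max\{1,k/k_0\}$ and
$$\lambda(k)=t^{1-1/\sqrt2},\qquad M(k)=\sqrt n\;t^{1-\sqrt2}.$$

**Proposition 2.** *For $1\le k\le\sqrt n$, the following hold.*

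*(a) $1\le\lambda(k)\le R$ and $k_1\le M(k)\le\sqrt n$.*

*(b) $\lambda(k)M(k)=\tau\,\lambda(M(k))$.*

*(c) $M(k)=\min\{\sqrt n,\ R^4\lambda(k)^2/k\}\ge\max\{\sqrt{n/k},\ R^4\lambda(k)^2/\sqrt n\}$.*

*(d) If $k\ge k_1$, then $\lambda(k)^2\ge\max\{\sqrt k,\ R^{4-2\sqrt2}\}$.*

Identity (b) is the source of the $\sqrt2$. In the next section, operators that use vectors of scale $k$ are controlled by vectors of scale $M(k)$. Identity (b) says that a single profile supplies this control at all scales.

## 3. A pair of spaces with cheap affine recourse

Let $m\in\{2n,2n+1\}$ and $N=n^3$. Let $k$ range over the powers of two in $[1,\sqrt n]$, and let $j,l$ range over $[N]$. Take independent standard Gaussian vectors $x_j\in\mathbb R^m$, $g_l\in\mathbb R^n$ and $h_{kl}\in\mathbb R^{m-n}$. Define
$$y_{kl}=\Big(\frac{\lambda(k)}\tau g_l,\ h_{kl}\Big),\qquad Z_k=\Big\{\sum_l\beta_ly_{kl}\ \Big|\ |\beta|_1\le1,\ |\beta|_\infty\le\frac1k\Big\}.$$
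The two $m$-dimensional spaces are given by
$$B_X=\operatorname{conv}\{\pm x_j\},\qquad B_Y=\operatorname{conv}\Big((B_{\ell_2^n}\times\{0\})\cup\bigcup_kZ_k\Big).$$

Let $T$ be the projection of $Y$ onto its first $n$ coordinates. The other coordinates do not count in the trace. Their purpose is to reveal which vectors $y_{kl}$ an operator uses. We write $u=(u_1,u_2)$ for $u:X\to Y$, and $v(y,z)=v_1y+v_2z$ for $v:Y\to X$.

**Proposition 3.** *With positive probability, the following hold.*

*(a) Let $(w_i)\subset\mathbb R^d$ be any one of the families $(x_j)$, $(g_l)$, $(h_{kl})$. For all vectors $c_i$ in a Euclidean space,*
$$\Big|\,\big\|\textstyle\sum_ic_i\otimes w_i\big\|_{HS}-\sqrt d\,\big(\sum_i|c_i|^2\big)^{1/2}\Big|\lesssim\textstyle\sum_i|c_i|.\tag{3}$$

*(b) All contractions $u:X\to Y$ and $v:Y\to X$ satisfy $\ell(u)\le4$, $\ell(v_1)\le4\tau$ and $\ell(v_2)\le4$.*

Fix such a realization. By (3), all the Gaussian vectors have length $\lesssim\sqrt n$. Also by (3), a matrix formed from $O(n)$ columns of one family has Euclidean operator norm $\lesssim\sqrt n$.

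**Theorem 2.** *All contractions $u:X\to Y$ and $v:Y\to X$ satisfy $\operatorname{tr}(Tuv)\lesssim\tau$.*

*Proof.* **Step 1: affine recourse.** The second projection of $B_Y$ lies in $\operatorname{conv}\{\pm h_{kl}\}$. Propositions 1 and 3(b) therefore give
$$u_2=\sum_{k,l}b_{kl}\otimes h_{kl},\qquad v_1=\sum_ja_j\otimes x_j,\qquad v_2=\sum_ja_j'\otimes x_j,$$
where $B:=\sum|b_{kl}|\lesssim1$, $\sum|a_j|\lesssim\tau$ and $\sum|a'_j|\lesssim1$. Since $v_1$ maps the Euclidean ball into $B_X$,
$$\|v_1\|_{HS}^2=\mathbb E|v_1^*\xi|^2\le\mathbb E\max_j\langle x_j,\xi\rangle^2\lesssim n.$$

Put $D_j=1+\sum_{k,l}|\langle b_{kl},x_j\rangle|$. We claim that, for all vectors $c_j$,
$$\sum_j|c_j|D_j\lesssim\sum_j|c_j|+\Big\|\sum_jc_j\otimes x_j\Big\|_{HS}.\tag{4}$$
Indeed, $\sum_j|c_j||\langle b,x_j\rangle|\le|b|\max_\pm\big|\sum_j\pm|c_j|x_j\big|$ for every $b$. Apply (3) to the scalars $\pm|c_j|$ and then to the vectors $c_j$, and sum over $b=b_{kl}$. In particular, $\sum_j|a_j|D_j\lesssim\sqrt n$.

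**Step 2: comparison with the exact recourse.** Since $ux_j\in B_Y$, we can write
$$ux_j=(e_j,0)+\sum_{k,l}\beta_{jkl}\,y_{kl},\qquad |e_j|\le1,\quad\sum_{k,l}|\beta_{jkl}|\le1,\quad|\beta_{jkl}|\le\frac1k .$$
Let $\Delta_{jkl}=\langle b_{kl},x_j\rangle-\beta_{jkl}$. Then $\sum_{k,l}\Delta_{jkl}h_{kl}=0$ and $|\Delta_j|_1\le D_j$. By (3),
$$|\Delta_j|\lesssim D_j/\sqrt n,\qquad\Big|\sum_l\Delta_{jkl}g_l\Big|\lesssim D_j\quad\text{for each }k.\tag{5}$$

We have $\operatorname{tr}(Tuv)=\sum_j\langle a_j,u_1x_j\rangle$, and the vectors $e_j$ contribute $\lesssim\tau$ to this sum. For each $k$, replace $\beta_{jkl}$ by $\langle b_{kl},x_j\rangle$. By (5), this costs
$$\lesssim\frac{\lambda(k)}\tau\sum_j|a_j|D_j\lesssim R\lambda(k)\le R^2\le\tau.$$
There are $O(\log n)$ values of $k$. We may thus fix $k$, drop it from $b_{kl}$ and $\beta_{jkl}$, and write $\lambda=\lambda(k)$ and $M=M(k)$. It remains to show that
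$$\Sigma(I):=\frac\lambda\tau\sum_{l\in I}\langle b_l,v_1g_l\rangle\lesssim\tau\qquad\text{for }I=[N].$$

**Step 3: small coefficients.** For each power of two $r$ with $1\le r\le R^4\lambda^2$, let
$$I_r=\{l: B/(2r)<|b_l|\le B/r\}.$$
Then $|I_r|\le2r\le2n$. The set $I_0$ of remaining indices satisfies $\sum_{I_0}|b_l|^2\lesssim1/(R^4\lambda^2)$. By Cauchy–Schwarz and (3),
$$\Sigma(I_0)\le\frac\lambda\tau\|v_1\|_{HS}\Big\|\sum_{I_0}b_l\otimes g_l\Big\|_{HS}\lesssim\frac{\lambda\sqrt n}\tau\Big(\frac{\sqrt n}{R^2\lambda}+1\Big)=\tau+R\lambda\lesssim\tau .$$

**Step 4: large coefficients.** Fix $r$ and let $I=I_r$. For $l\in I$, let $\tilde\beta_{jl}$ be the median of $0$, $\beta_{jl}$ and $\langle b_l,x_j\rangle$. Put $F_{jl}=\langle b_l,x_j\rangle-\tilde\beta_{jl}$. Then
$$|\tilde\beta_j|_1\le1,\qquad|\tilde\beta_j|_\infty\lesssim\psi:=\min\Big\{\frac1k,\frac{\sqrt n}r\Big\},\qquad|F_j|\le|\Delta_j|\lesssim\frac{D_j}{\sqrt n}.$$

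Let $k'$ be the largest power of two not exceeding $M$. Put $\lambda'=\lambda(k')$ and $H=\lceil r/k'\rceil$. Proposition 2(c) gives $r\psi\le M$, so $H\psi\lesssim1$. Distribute $I$ independently and uniformly over $H$ groups. By Chernoff's bound and a union bound, some outcome satisfies, for every group $G$ and every $j$,
$$|G|\lesssim k',\qquad\sum_{l\in G}\tilde\beta_{jl}^2\lesssim\frac\psi H+\psi^2\lesssim\frac1{H^2}.$$

The definition of $Z_{k'}$ gives $\|\sum_{l\in G}\xi_ly_{k'l}\|_Y\lesssim k'\max_l|\xi_l|$. Applying Proposition 1 to each group, we obtain
$$vy_{k'l}=\sum_jA_{jl}x_j\quad(l\in I),\qquad\sum_j\big|(A_{jl})_{l\in G}\big|\lesssim k'\quad\text{for every }G.$$
Let $C_{jl}=A_{jl}-\langle a_j',h_{k'l}\rangle$. Then $\sum_jC_{jl}x_j=(\lambda'/\tau)v_1g_l$, and hence
$$\frac{\lambda'}\lambda\Sigma(I)=\sum_j\langle A_j,\tilde\beta_j\rangle-\sum_j\Big\langle a_j',\sum_{l\in I}\tilde\beta_{jl}h_{k'l}\Big\rangle+\sum_j\langle C_j,F_j\rangle .$$

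The first sum is $\lesssim Hk'/H\le M$. By (3) and Proposition 2(c), the second has modulus $\lesssim\sqrt{n/k}+1\lesssim M$. For the third, observe that
$$\sum_j|C_j|\lesssim Hk'+\sqrt n\lesssim r+\sqrt n,\qquad\Big\|\sum_jC_j\otimes x_j\Big\|_{HS}\lesssim\frac{\lambda'}\tau\sqrt n\,\|v_1\|_{HS}\lesssim\frac{\lambda'n}\tau .$$
By (4), the third sum is $\lesssim r/\sqrt n+1+\lambda'R\lesssim M+\lambda'R$. Proposition 2(b) now yields
$$\Sigma(I)\lesssim\lambda M/\lambda'+R\lambda\lesssim\tau.$$
Summing over the $O(\log n)$ values of $r$ finishes the proof. ∎

Since $\operatorname{tr}T=n$, equation (1) gives $\mathrm{wf}(Y,X)\gtrsim n/\tau\approx m^\kappa$. This proves Theorem 1(i).

## 4. A matching bound for polytopes

We first produce a pair of contractions with large trace. We do so for quotient spaces, which later allows us to handle an arbitrary $T$ in (1). A *quotient map* sends the unit ball onto the unit ball.

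**Assumption 1.** *The number $n$ is a power of two, and $q_X:\tilde X\to X$ and $q_Y:\tilde Y\to Y$ are quotient maps. Both $X$ and $Y$ have dimension at least $n$. The dimensions of $\tilde X,\tilde Y$ and the number of vertices of the polytope $B_X$ are at most $n^c$.*

Define
$$\rho=\max\{\operatorname{tr}(q_Xvq_Yu)\mid u:X\to\tilde Y\text{ and }v:Y\to\tilde X\text{ are contractions}\}.$$

### 4.1. Blocks of contact points

The *width* of an operator $b:Y\to\ell_2^k$ is $W(b)=\ell(b^*)$.

**Proposition 4.** *Under Assumption 1, let $m\le\sqrt n$ and let $b_1,\dots,b_m$ have width at least $w$. Put $b=(b_1,\dots,b_m)$ and $\Lambda=\max_{y\in B_Y}\sum_i|b_iy|$. Then*
$$\rho\gtrsim\min\Big\{\frac{mw}\Lambda,\ \frac{\sqrt n\,w}{W(b)}\Big\}.$$

Give $Y$ the Euclidean structure of John's theorem. For contact points $f_1,\dots,f_n$ and $S\subseteq[n]$, write
$$W(S)=\Big(\mathbb E\Big\|\sum_{l\in S}\xi_lf_l\Big\|_{Y^*}^2\Big)^{1/2}.$$
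For nonempty $S$, we have $1\le W(S)\le\sqrt{|S|}$. A *dyadic interval* of length $r=2^i$ is a set $\{ar+1,\dots,(a+1)r\}\subseteq[n]$ with $a$ an integer.

**Proposition 5.** *The contact points can be chosen so that the following hold.*

*(a) $W(S)\lesssim W(I_Y)$ for every $S$.*

*(b) Let $S$ lie in a dyadic interval of length $r$, and let $t\in[1/n,1]$ be a power of two. If some $y\in B_Y$ has $|f_l(y)|\ge t$ for all $l\in S$, then*
$$t|S|\lesssim\sqrt{|S|r/n}+W(S).$$

### 4.2. A pair of contractions with large trace

**Theorem 3.** *Under Assumption 1, $\rho\gtrsim\tau$.*

*Proof.* Put $\Theta=\tau/\rho$, and suppose that $\Theta$ exceeds a sufficiently high power of $\log n$. Write $a\gg b$ for $a\gtrsim\Theta b$. Proposition 4 with $m=1$ and $b_1=I_Y$ gives $W(I_Y)\lesssim\rho$. Hence $\tau\gg W(S)$ for every $S$.

**Step 1: three alternatives.** Let $m\le\sqrt n$ disjoint sets, each of width $\gtrsim w$, lie in a dyadic interval of length $r$. Let $U$ be their union. We claim that one of the following holds.

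- (A) $\sqrt r\gg Rw\sqrt m$.
- (B) Some $S\subseteq U$ has $W(S)\gg wm/\tau$ and $W(S)/\sqrt{|S|}\gg w\sqrt m/\tau$.
- (C) $W(U)\gg Rw$.

To see this, apply Proposition 4 with each $b_i$ listing the functionals of one set. Either (C) holds, or $\Lambda\gg wm/\tau$.

To bound $\Lambda$, fix $y\in B_Y$ and consider the level sets $S=\{l\in U:t\le|f_l(y)|<2t\}$, for powers of two $t\ge1/n$. Such a set contributes at most $2t\min\{|S|,\sqrt{m|S|}\}$ to $\sum_i|b_iy|$. The entries below $1/n$ contribute at most one. Proposition 5(b) therefore gives
$$\Lambda\lesssim\sqrt{mr/n}+\max_{\emptyset\ne S\subseteq U}W(S)\min\{1,\sqrt{m/|S|}\}.$$
The two terms lead to (A) and (B), respectively. When $r=n$, (B) implies (A), because $W(S)\le\sqrt{|S|}$.

**Step 2: types.** Let $r_0$ be the largest power of two not exceeding $R^6$. Consider a nonempty set of size $k$ and width $w$. Call it *local* if it lies in a dyadic interval of length $r_0$, and *good* if $w\ge\sqrt k/R$. Its *type* is the first of the following that applies, if any.

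1. It is good, and $w\ge\sqrt n/R^2$.
2. It is good, $w\ge n^{1/4}/R$, and $w^2\ge\sqrt{nk}/R^3$.
3. It is good and local, $w\ge R$, and $w^5\ge(nk)^{3/2}/R^{11}$.
4. It is local, and $k\le\sqrt n$.

A set of type 4 has *score* $\Phi=1$ if $k=1$, and $\Phi=w/\lambda(\max\{k,k_1\})$ otherwise.

**Step 3: peeling.** Repeatedly remove, from what is left of $[n]$, a subset of smallest type. If that type is 4, choose a subset of largest score. Singletons have type 4, so the process exhausts $[n]$, and every removed set of type 4 has score at least one.

Classify the removed sets by type, and by size and width up to a factor of two. Singletons form their own class. There are $O(\log^2n)$ classes, so one of them covers $\gtrsim n$ indices. Let $k$ and $w$ be the size and width of its first member.

Every subset of the union of this class was available when that member was removed. Thus no such subset has smaller type. If the class has type 4, no such subset of type 4 has a larger score than the first member.

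Suppose each member lies in a dyadic interval of length $r$. Then one such interval contains $\gtrsim r/k$ members. Hence, for any $m$ with $1\lesssim m\lesssim\min\{\sqrt n,r/k\}$, we can apply Step 1 to $\approx m$ members, with $|U|\lesssim km$. We now derive a contradiction for each type.

*Type 1.* Take $r=n$ and $m=\min\{\sqrt n,n/k\}$. Then $Rw\sqrt m\ge\sqrt n$, which excludes (A) and (B). Also $Rw\ge\tau$, which excludes (C).

*Type 2.* Take $r=n$ and $m=\tau^2/w^2$. The defining inequalities give $m\le\sqrt n$ and $km\le n$. Since $Rw\sqrt m=\sqrt n$, only (C) is possible. But
$$Rw\ge n^{1/4}\ge\sqrt n/R^2,\qquad Rw\ge\sqrt{nk}/(wR^2)=\sqrt{km}/R.$$
So $U$ has type 1.

*Type 3.* The first member is not of type 1, so $R^6\le R^4w^2\le n$. Let $r$ be the largest power of two not exceeding $R^4w^2$, and let $m=R^4w^2/k$. Goodness gives $m\ge R^2$. Also $m\le\sqrt n$. Otherwise, we would have $w^2/\sqrt k>n^{1/4}/R\ge\sqrt n/R^3$ and $w\ge R\ge n^{1/4}/R$, which means type 2.

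Goodness excludes (A). Under (C), $U$ has type 1, because $Rw=\sqrt{km}/R$ and $Rw\ge R^2\ge\sqrt n/R^2$. Under (B), put $w_*=wm/\tau$. Then
$$\frac{w_*}{\sqrt m}\ge\frac{R^2}\tau\ge\frac1R,\qquad\frac{w_*^2}{\sqrt m}=\frac{R^8w^5}{nk^{3/2}}\ge\frac{\sqrt n}{R^3},\qquad w_*^2\ge\frac{\sqrt n}{R^2},$$
where the last inequality uses $m\ge R^2$. Since $W(S)\gg w_*$ and $W(S)/\sqrt{|S|}\gg w_*/\sqrt m$, the set $S$ has type at most 2.

*Type 4 with $k=1$.* Take a power of two $r\in(\sqrt n/2,\sqrt n]$, and $m=r$. Alternative (A) is impossible. Each of (B) and (C) yields a local set of size at most $\sqrt n$ and width $\gg R$. Since $\lambda\le R$, this set has smaller type or a score larger than one.

*Type 4 with $k\ge2$.* Put $\bar k=\max\{k,k_1\}$ and $\bar\lambda=\lambda(\bar k)$, so that $w=\Phi\bar\lambda$ with $\Phi\ge1$. Take $r=r_0$ and $m=M(\bar k)=R^4\bar\lambda^2/\bar k$. Then $km\le R^4\bar\lambda^2\le R^6$. By Proposition 2(d),
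$$w\sqrt m\ge R^2\bar\lambda^2/\sqrt{\bar k}\ge R^2.\tag{6}$$
This excludes (A). We will also use the numerical inequality
$$R^{3-2\sqrt2}\ge R^{(3\sqrt2-4)/2}=n^{3/2}/R^{11}.\tag{7}$$

Under (C), the local set $U$ has $W(U)\gg R\bar\lambda$ and $|U|\lesssim R^4\bar\lambda^2$. It is therefore good, and
$$W(U)^5/|U|^{3/2}\gg\bar\lambda^2/R\ge R^{3-2\sqrt2}.$$
By (7), it has type at most 3.

Under (B), Proposition 2(b) gives $wm/\tau=\Phi\lambda(m)$. Suppose first that $|S|\le\sqrt n$. Since $m\ge k_1$ and $1-1/\sqrt2<1/2$,
$$W(S)\gg\Phi\lambda(m)\max\{1,\sqrt{|S|/m}\}\ge\Phi\,\lambda(\max\{|S|,k_1\}).$$
So $S$ has smaller type or a score larger than $\Phi$.

Suppose instead that $|S|>\sqrt n=R^{3+1/\sqrt2}$. By (6), $W(S)/\sqrt{|S|}\gg R^2/\tau=R^{-1/\sqrt2}$. Hence $S$ is good, $W(S)\ge R$, and
$$W(S)^5/|S|^{3/2}\ge R^{-5/\sqrt2}|S|\ge R^{3-2\sqrt2}.$$
By (7), $S$ has type at most 3. Every case is contradictory, so $\Theta\lesssim1$. ∎

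### 4.3. From large trace to weak factorization

**Proposition 6.** *Let $\dim E=n$, and let $T:E\to E$ satisfy $\operatorname{tr}T=n$ and $\|T\|\le\sqrt n$. Put $J=\lceil\log_2n\rceil$. There are $\theta\in[1/2,\sqrt n]$, a space $E'$ of dimension $\gtrsim n/\theta$, and contractions $\pi_0,\dots,\pi_J:E\to E'$ such that*
$$\pi_j=\frac4\theta\,\pi_{j-1}T\quad(j\in[J]),\qquad B_{E'}=\operatorname{conv}\bigcup_{j\in[J]}\pi_jB_E.$$

*Proof of Theorem 1(ii).* Taking adjoints shows that $\mathrm{wd}(X,Y)=\mathrm{wd}(X^*,Y^*)$, and likewise for $\rho_I$. We may therefore assume that $B_X$ has at most $n^c$ vertices. Let $(E,F)$ be either $(X,Y)$ or $(Y,X)$. By (1), it suffices to prove that $\rho_T(E,F)\gtrsim n^{1-\kappa}$ whenever $\operatorname{tr}T=n$.

Rank-one operators show that $\rho_T\ge\|T\|$, so we may assume $\|T\|\le\sqrt n$. By Proposition 6, $q(z_1,\dots,z_J)=\sum_j\pi_jz_j$ is a quotient map from $\ell_1^J(E)$ onto $E'$. If $E=X$, then $B_{E'}$ has at most $Jn^c$ vertices.

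Apply Theorem 3 to $q$ and the identity of $F$, with $n$ replaced by the largest power of two not exceeding $\dim E'$. This number is $\gtrsim\sqrt n$, so Assumption 1 holds with a larger constant $c$. We obtain contractions $u:E'\to F$ and $(v_1,\dots,v_J):F\to\ell_1^J(E)$ with
$$(n/\theta)^{1-\kappa}\lesssim\sum_j\operatorname{tr}(\pi_jv_ju)=\frac4\theta\sum_j\operatorname{tr}(Tv_ju\pi_{j-1})\le\frac{4J}\theta\,\rho_T(E,F).$$
Since $\theta\ge1/2$, it follows that $\rho_T(E,F)\gtrsim n^{1-\kappa}$. ∎

## Appendix A. Proofs of Results

**Proof of Proposition 1.** By conic duality, the least value of $\sum_j|a_j|$ equals the maximum of $\operatorname{tr}(\varphi w)$ over operators $\varphi:E\to\ell_2^d$ with $|\varphi w_j|\le1$ for all $j$. For such $\varphi$,
$$\operatorname{tr}(\varphi w)=\mathbb E\langle\varphi w\xi,\xi\rangle\le\mathbb E\Big[\|w\xi\|\max_j|\langle\varphi w_j,\xi\rangle|\Big]\le C\sqrt{\log2N}\,\ell(w).\qquad∎$$

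**Proof of Proposition 2.** Put $\gamma=1-1/\sqrt2=1/(2+\sqrt2)$. The variable $t$ ranges from $1$ to $\sqrt n/k_0=R^{2+\sqrt2}$. At the upper end, $\lambda=R$ and $M=\sqrt nR^{-\sqrt2}=k_1$. This gives (a).

Since $\lambda(M)=R(M/\sqrt n)^\gamma$, we have $\lambda(k)M/\lambda(M)=\tau\,t^{\gamma+(1-\sqrt2)(1-\gamma)}$. The exponent is zero, which gives (b).

The equality in (c) follows from $2\gamma-1=1-\sqrt2$ and $R^4/k_0=\sqrt n$. The inequalities follow from $t\le k\le\sqrt n$, $\sqrt2-1<1/2$ and $R^4\lambda^2\le n$.

Finally, $\lambda(k_1)^2=R^{4-2\sqrt2}\ge R^{(6-\sqrt2)/4}=\sqrt{k_1}$. Since $2\gamma>1/2$, this gives (d). ∎

**Proof of Proposition 3.** (a) For a standard Gaussian matrix $G$ with $d$ rows and a bounded symmetric set $\mathcal C$, the matrix deviation inequality (Vershynin 2018, Theorem 9.1.1) states that
$$\mathbb E\sup_{c\in\mathcal C}\big||Gc|-\sqrt d\,|c|\big|\le C\,\mathbb E\sup_{c\in\mathcal C}\langle\xi,c\rangle.$$
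Take $\mathcal C$ to be the $\ell_1$-ball. By Markov's inequality, (3) holds for scalar coefficients and all three families with probability at least $0.9$. For vector coefficients, apply the scalar case to $\langle c_i,\xi\rangle$ and take $L_2$-norms.

(b) Condition on $Y$, which is independent of $(x_j)$. The operators $u:\ell_2^m\to Y$ with $\ell(u)=1$ have a $1/(4n)$-net, in the norm $\ell$, of size at most $(12n)^{m^2}$. For a fixed $u$, Gaussian moment comparison and the Paley–Zygmund inequality give $\mathbb P(\|u\xi\|\ge1/2)\ge c_0$, for an absolute $c_0>0$. Hence, except with probability $(12n)^{m^2}(1-c_0)^N=o(1)$, every net point has $\max_j\|ux_j\|\ge1/2$.

We have $\|wx\|\le\ell(w)|x|$ for every operator $w$, and $|x_j|\le n$ by (a). It follows that $\ell(u)\le4\max_j\|ux_j\|$ for all $u$.

Next condition on $X$, and apply the same argument to the points $(g_l,h_{1l})$. Since $y_{1l}\in B_Y$, the operator $(v_1/\tau,v_2)$ has $\ell$-norm at most $4$. By Jensen's inequality, so do its two parts. ∎

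**Proof of Proposition 4.** Let $d=\lfloor n/m^2\rfloor$. Draw independent contact points $\varphi_{ij}$ of $X$, for $i\in[m]$ and $j\in[d]$. For a vertex $z$ of $B_X$, put $\sigma_i(z)=(\sum_j\varphi_{ij}(z)^2)^{1/2}$. We have $\varphi_{ij}(z)^2\le1$ and $\mathbb E\sigma_i(z)^2\le d/n\le1/m^2$.

Chernoff's bound first shows that $\sigma_i(z)\le C\sqrt{\log n}$, with failure probability an arbitrarily high negative power of $n$. Applied again to the variables truncated at this level, it shows that $\sum_i\sigma_i(z)\lesssim1$. A union bound gives a realization for which this holds at every vertex. Fix it, and choose unit vectors $\tilde x_{ij}\in\tilde X$ with $\varphi_{ij}(q_X\tilde x_{ij})=1$.

Since $q_Y^*$ is isometric, Pisier's estimate gives operators $b_i'$ into $\tilde Y$ with $\ell(b_i')\le1$ and $\operatorname{tr}(b_iq_Yb_i')\gtrsim w$. With independent standard Gaussian vectors $\xi_{ij}$, define
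$$uz=\sum_{i,j}\varphi_{ij}(z)\,b_i'\xi_{ij},\qquad vy=\sum_{i,j}\langle\xi_{ij},b_iy\rangle\,\tilde x_{ij}.$$
By independence, $\mathbb E\operatorname{tr}(q_Xvq_Yu)=d\sum_i\operatorname{tr}(b_iq_Yb_i')\gtrsim mdw$.

For a vertex $z$, the Gaussian vector $uz$ satisfies $\mathbb E\|uz\|\le\sum_i\sigma_i(z)\lesssim1$. There are at most $n^c$ vertices, so moment comparison gives $\mathbb E\|u\|^2\lesssim1$.

Also $\|v\|\le\max_{y\in B_Y}\sum_{i,j}|\langle\xi_{ij},b_iy\rangle|$. By (2) and moment comparison,
$$(\mathbb E\|v\|^2)^{1/2}\lesssim d\Lambda+\sqrt d\,W(b).$$
Therefore $mdw\lesssim\rho\,(d\Lambda+\sqrt d\,W(b))$. Since $m\sqrt d\approx\sqrt n$, the result follows. ∎

**Proof of Proposition 5.** Draw the $f_l$ independently. We have $n\le\dim Y\le n^c$, so the matrix Chernoff bound (Tropp 2012) gives $\|\sum_lf_l\otimes f_l\|\le C\log n$ with probability at least $0.9$. Comparing Gaussian covariances proves (a).

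For (b), consider a set $P\subseteq[n]$ and values $p=(p_l)_{l\in P}$ in $n^{-2}\mathbb Z\cap[-1,1]$. If possible, choose $z(P,p)\in B_Y$ with $|f_l(z(P,p))-p_l|\le n^{-2}$ for all $l\in P$. Make this choice depend only on $p$ and $(f_l)_{l\in P}$. Each of the other functionals then has modulus at least $t/2$ at this point with probability at most $4/(nt^2)$, independently.

There are $n^{O(|P|+1)}$ choices of $P$ of a given size, together with $p$, $t$ and a dyadic interval $I$. Write $r=|I|$. By Chernoff's bound, with probability at least $0.9$, all choices satisfy
$$\big|\{l\in I:|f_l(z(P,p))|\ge t/2\}\big|\le C\Big(\frac r{nt^2}+(|P|+1)\log n\Big).\tag{8}$$

Now let $S\subseteq I$, $t$ and $y$ be as in (b), with $S$ nonempty. Put $\delta=C_0W(S)/(t|S|)$ for a large absolute constant $C_0$. If $\delta\ge1$, there is nothing to prove. Otherwise, select each element of $S$ independently with probability $\delta$. By (2) and Markov's inequality, some selected set $P$ has $|P|\le4\delta|S|$ and
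$$\delta\sum_{l\in S}|f_l(z)|\le\sum_{l\in P}|f_l(z)|+\frac{\delta t|S|}8\qquad\text{for all }z\in2B_Y.$$

Let $p$ be a rounding of $(f_l(y))_{l\in P}$, and take $z=y-z(P,p)$. Then $|f_l(z)|\le2n^{-2}$ on $P$, so the average of $|f_l(z)|$ over $S$ is at most $t/4$. Thus $|f_l(z(P,p))|\ge t/2$ on at least half of $S$. By (8),
$$|S|\lesssim r/(nt^2)+W(S)/t.$$
Hence either $t^2|S|\lesssim r/n$ or $t|S|\lesssim W(S)$, which proves (b). ∎

**Proof of Proposition 6.** The eigenvalues of $T$ sum to $n$ and have modulus at most $\sqrt n$. Those of modulus below $1/2$ account for at most $n/2$. A dyadic decomposition therefore gives $\theta\in[1/2,\sqrt n]$ and $p\gtrsim n/\theta$ eigenvalues of modulus at least $\theta$.

Use John's Euclidean structure, and let $s_1\ge s_2\ge\cdots$ be the singular values of $T^J$. Then $s_1\le n^J$. Weyl's inequality between eigenvalues and singular values gives $s_1\cdots s_p\ge\theta^{Jp}$. Suppose exactly $p'$ of these $p$ singular values are at least $(\theta/2)^J$. Then $n^{p'}(\theta/2)^{p-p'}\ge\theta^p$, so $p'\ge p/\log_2(4n)$.

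Let $V\subseteq E^*$ be spanned by the corresponding $p'$ left singular vectors, and put $Q=4T/\theta$. For $g\in V$,
$$\|(Q^*)^Jg\|\ge2^Jn^{-1/2}\|g\|\ge\|g\|.$$
Give $V$ the norm $\max_{j\in[J]}\|(Q^*)^jg\|$, and let $E'$ be its dual. Let $\pi_0:E\to E'$ be restriction to $V$, and put $\pi_j=\pi_0Q^j$. The last display shows that $\pi_0$ is a contraction. The definition of the norm gives $B_{E'}=\operatorname{conv}\bigcup_{j\in[J]}\pi_jB_E$, so the other $\pi_j$ are contractions as well. ∎
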